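\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Cont}{{\mathcal C}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Al}{{\mathsf A}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\veps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent{\sc #1}}

\begin{document}

\title[The Yomdin--Gromov lemma with a single chart]{The Yomdin--Gromov lemma with a single chart, and smoothing that preserves the image}
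\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Yomdin--Gromov lemma holds with one bijective chart. Given a definable family of continuous maps from a cube to a bounded set, there are homeomorphisms of the cube that, together with the reparametrized maps, are of class $\Cont^p$ with uniformly bounded derivatives. It follows that compact definable sets have $\Cont^p$ triangulations with simplices of unit norm, whose number is bounded in families. For semialgebraic sets this number is polynomial in the complexity and in $p$. We deduce that continuous definable maps can be smoothed without changing their image, with derivative estimates that on polyhedra are the optimal ones.
\end{abstract}

\maketitle

\section{Introduction}

Convolution does more than approximate a continuous map by smooth ones: it also estimates their derivatives. If $\omega_f(\delta):=\sup\{|f(x)-f(y)|:|x-y|\le\delta\}$, then smoothing $f$ at scale $\delta$ gives a map $g$ with
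\begin{equation}\label{conv}
\|f-g\|\le\omega_f(\delta),\qquad |\partial^\alpha g|\le (C/\delta)^{|\alpha|}\,\omega_f(\delta)\quad(|\alpha|\ge1),
\end{equation}
where $\|\cdot\|$ is the uniform norm. However, convolution moves the values of $f$ off the target space, and a singular target has no smooth retraction to bring them back.

For tame targets, approximation is possible all the same. We fix an o-minimal structure on the real field, and \emph{definable} refers to it \cite{vD}. Ohmoto and Shiota \cite{OS} constructed triangulations of class $\Cont^1$, and Fernando and Ghiloni \cite{FG1,FG2} showed how differentiable triangulations yield differentiable approximations. Paw\l{}ucki \cite{Pa} then proved that for each continuous definable map $f$ on a compact set and each integer $p$ there is a triangulation $h$ such that $h$ and $f\circ h$ are of class $\Cont^p$. Using this, Carbone proved that even the image can be kept.

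\begin{thm}[\cite{Ca1}]\label{carbone}
A continuous definable map $f$ on a compact definable set $X$ is a uniform limit of definable $\Cont^p$ maps $g$ with $g(X)=f(X)$.
\end{thm}

Later work treats locally definable maps \cite{Ca2}, $\Cont^\infty$ triangulations in low dimensions \cite{FGP} and Nash approximation \cite{CF}. These results give no estimate like \eqref{conv}. Such an estimate requires triangulating $f$ on all the cubes of a fine grid with the same bounds, whereas Paw\l{}ucki's theorem concerns one map at a time and does not bound the derivatives.

Uniform bounds are the subject of another theory. Write $I:=[0,1]$. The lemma of Yomdin \cite{Yo1} and Gromov \cite{Gr} (see also \cite{Bu}) covers a semialgebraic subset of $I^n$ by charts of unit $\Cont^p$ norm, whose number depends only on $n$, $p$ and the complexity $d$ of the set. Pila and Wilkie \cite{PW} extended it to definable families; see also \cite{KPV,BN2}. Cluckers, Pila and Wilkie \cite{CPW} made the number of charts polynomial in $p$ for subanalytic families, and Binyamini and Novikov \cite{BN1} made it polynomial in both $d$ and $p$. Novikov and Zak \cite{NZ} obtained cylindrical parametrizations. Yomdin describes the lemma as a quantitative counterpart of the triangulation theorem \cite[\S1]{Yo2}. Yet the charts in these results may collapse their boundaries and need not agree where they meet, so they cannot be assembled into a continuous map. For first derivatives, Valette's Lipschitz triangulations \cite{Va} do combine topological and metric control. We consider all orders.

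\begin{prob}\label{problem}
Can the Yomdin--Gromov charts be chosen to form a triangulation? In other words, can $\Cont^p$ triangulations be constructed with bounds that are uniform in families?
\end{prob}

The following example shows why one cannot simply pass to limits in the parameter.

\begin{example}
Let $f_a(x):=\min\{1,x/a\}$ for $x\in I$ and $a\in(0,1]$. Let $\varphi_a$ be increasing homeomorphisms of $I$ such that each $f_a\circ\varphi_a$ is $B$-Lipschitz. Then $\varphi_a([0,1/B])\subset[0,a]$, so no limit of the $\varphi_a$ as $a\to0$ is injective.
\end{example}

We solve Problem \ref{problem} affirmatively. For maps on a cube, a single chart is enough. Let $\Hh_n$ be the group of homeomorphisms of $I^n$ that map every face onto itself. Derivative bounds are understood componentwise. The symbol $\poly_{n,l}(\cdot)$ denotes a polynomial that depends only on the subscripts, and complexity is defined in \S\ref{complexity}.

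\begin{thm}[Single chart]\label{main}
Let $f_a:I^n\to[-1,1]^m$, $a\in A\subset\R^l$, be a definable family of continuous maps and let $p\ge1$. Then there exist a constant $B$ and a definable family $\varphi_a\in\Hh_n$ such that $\varphi_a$ and $f_a\circ\varphi_a$ are of class $\Cont^p$ and
$$
|\partial^\alpha\varphi_a|\le B^{|\alpha|},\qquad|\partial^\alpha(f_a\circ\varphi_a)|\le B^{|\alpha|}\qquad(a\in A,\ 1\le|\alpha|\le p).
$$
If the family is semialgebraic of complexity $d$, then $B$ and the complexity of the family $\varphi_a$ are at most $\poly_{n,l}(d,p)$.
\end{thm}

\begin{thm}[Uniform triangulation]\label{triang}
Let $X_a\subset I^n$, $a\in A\subset\R^l$, be a definable family of compact sets, $f_a:X_a\to[-1,1]^m$ a definable family of continuous maps, and $E_{i,a}\subset X_a$ finitely many definable families of subsets. Let $p\ge1$. Then $A$ splits into finitely many definable sets, over each of which there are a finite simplicial complex $K$ of $\R^n$ and a definable family of homeomorphisms $h_a:|K|\to X_a$ such that:
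\begin{itemize}
\item[(i)] each $E_{i,a}$ is a union of images of open simplices;
\item[(ii)] $h_a$ is a $\Cont^p$ embedding on each open simplex;
\item[(iii)] on each closed simplex, identified affinely with the standard one, $h_a$ and $f_a\circ h_a$ are of class $\Cont^p$ and their derivatives of orders $1,\dots,p$ are bounded by $1$.
\end{itemize}
For semialgebraic data of total complexity $d$, the number of simplices, the number of pieces of $A$ and the complexity of $h$ are at most $\poly_{n,l}(d,p)$.
\end{thm}

The polynomial dependence on $p$ gives small meshes of singular sets. Approximation by polynomial patches is one of the applications of parametrization proposed in \cite{Yo2}; here the patches fit together continuously.

\begin{cor}\label{mesh}
Let $X\subset I^n$ be a compact semialgebraic set of complexity $d$ and let $0<\veps<1/2$. There are a triangulation $h:|K|\to X$ with $\poly_n(d,\log(1/\veps))$ simplices and a continuous map $P:|K|\to\R^n$, polynomial of degree $O_n(\log(1/\veps))$ on each simplex, such that $\|h-P\|\le\veps$.
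\end{cor}

Finally, we obtain Theorem \ref{carbone} with estimates.

\begin{thm}[Smoothing that preserves the image]\label{approx}
For each non-empty compact definable set $X\subset\R^n$ there is a definable function $\theta:(0,1]\to(0,1]$ with the following property. Given a continuous definable map $f:X\to\R^m$ and $p\ge1$, there is a constant $C$ such that for every $\delta\in(0,1]$ some definable $\Cont^p$ map $g$, defined near $X$, satisfies on $X$
$$
g(X)=f(X),\qquad\|f-g\|\le\omega_f(\delta),\qquad|\partial^\alpha g|\le(C/\theta(\delta))^{|\alpha|}\omega_f(\delta)\quad(1\le|\alpha|\le p).
$$
The constant $C$ is uniform in definable families of maps $f$. If $X$ is definably bi-Lipschitz homeomorphic to a polyhedron, one may take $\theta(\delta)=c\delta$ with $c>0$, so that \eqref{conv} holds up to order $p$. If $X=I^n$, one may take $\theta(\delta)=\delta$ and $g=f\circ\varphi$ with $\varphi\in\Hh_n$ of class $\Cont^p$; then $C\le\poly_n(d,p)$ for $f$ semialgebraic of complexity $d$.
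\end{thm}

The estimate \eqref{conv} is optimal even without any condition on the image. Indeed, if $g$ is $\delta$-close to $|x|$ on $[-1,1]$, $k\ge2$ and $\delta$ is small, then a $k$th finite difference with step $2^k\delta$ gives $\|g^{(k)}\|\ge(2^k\delta)^{1-k}$.

The proof of Theorem \ref{main} is by induction on $n$. The slices of the cube have good charts, but these jump at finitely many levels. The main point is that the two charts at a jump have a common reparametrization, and each of them can be joined to it by an isotopy with bounded derivatives. The same induction removes the singularities of $f$, so we do not use Paw\l{}ucki's theorem. Note that \cite{Pa} gives some things that we do not discuss: it holds over any real closed field, and its maps extend to a neighbourhood of $|K|$.

\section{Preliminaries}

\subsection{Families}
In Sections 2--5 the data depend definably on a parameter $a\in A\subset\R^l$, which we omit from the notation, and so do all the objects that we construct. A number is \emph{bounded} if it has a bound independent of $a$. We often apply a statement with additional parameters.

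We use freely $\Cont^p$ cell decomposition, the monotonicity theorem and definable choice \cite{vD}. Decompositions are taken in the total space, with the parameters as first coordinates. Thus the number of cells is bounded, and after partitioning $A$ their arrangement does not depend on $a$. A continuous function $u:X\to[1,3]$ on a compact set extends continuously, with values in $[1,3]$, by Tietze's formula $\inf_{y\in X}u(y)|x-y|/\dist(x,X)$. So continuous extensions exist in families.

\subsection{Complexity}\label{complexity}
The \emph{complexity} of a semialgebraic set is the least sum of the degrees of polynomials whose signs determine it. For a map we add up the complexities of the graphs of its components, and for a family we use the total space. Each statement of Sections 2--5 includes the following addendum: \textit{if the data are semialgebraic, and their complexity and the constants in the hypotheses are at most $d$, then all bounds and complexities in the conclusion are at most $\poly_{n,l}(d,p)$.} It rests on two facts about spaces of fixed dimension.

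(a) Sets of total complexity $d$ admit a compatible cylindrical decomposition into Nash cells of total complexity $\poly(d)$ \cite[Ch.~5 and 11]{BPR}. Hence Boolean operations, the elimination of one quantifier and definable choice have polynomial cost. So do the maximum and the increasing rearrangement of polynomially many functions.

(b) On each cell of a suitable decomposition, a semialgebraic function $u(a,x)$ of complexity $d$ is a simple root of a polynomial of degree $\poly(d)$. Over the cells that are open in $x$, implicit differentiation expresses $\partial_x^\alpha u$ as a rational function of $(a,x,u)$ of degree $\poly(d)|\alpha|$. A continuous $u$ is $\Cont^p$ near a point exactly when these generic derivatives of order $\le p$ extend continuously there. Hence the $\Cont^p$ locus of $u$, and the derivatives of $u$ on it, have complexity $\poly(d,p)$.

Each proof below consists of a number of rounds that depends only on $n$. In one round we apply, in parallel, polynomially many such operations or earlier statements. The number of variables stays bounded in terms of $n$ and $l$, and orders of differentiability are only multiplied by constants depending on $n$. The complexities are therefore polynomial, and it remains to follow the bounds on derivatives.

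\subsection{Bounded maps and flattening}
A map on a closed box or simplex is $\Cont^p$ if it is so in the interior and its derivatives of order $\le p$ extend continuously. We call it \emph{$p$-bounded} if moreover $|\partial^\alpha F|\le B^{|\alpha|+1}$ for $|\alpha|\le p$, with $B$ bounded. Sums, products and compositions of two $p$-bounded maps are $p$-bounded, with a constant polynomial in $B$ and $p$. Indeed, for an inner map with $k$ components, the chain rule gives at most $(kp)^{|\alpha|}$ terms, each at most $B^{3|\alpha|+1}$.

For $u\in I$ put $\br{u}:=\min\{u,1-u\}$. Let $N:=p+1$ and
$$
\lambda(u)=\lambda_p(u):=\frac{u^N}{u^N+(1-u)^N}.
$$
This is an increasing homeomorphism of $I$, and for $0<u<1$ and $j\ge1$
\begin{equation}\label{lambda}
\br{\lambda(u)}\le(2\br u)^N,\qquad|\lambda^{(j)}(u)|\le2\,j!\,(8N/\br u)^j\br{\lambda(u)}.
\end{equation}
The first inequality is immediate. For the second, let $w$ be complex with $|w-u|\le\br u/(8N)$. Then $(w/u)^N$ and $((1-w)/(1-u))^N$ are within $1/3$ of $1$, so $|\lambda(w)|\le2\lambda(u)$ and $|1-\lambda(w)|\le2(1-\lambda(u))$. Now apply Cauchy's estimates.

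Thus $\lambda$ is $p$-bounded, and its derivatives of orders $1,\dots,p$ vanish at $0$ and $1$. We define $\Cont^p$ functions on $\R$ as follows: $\Lambda$ extends $\lambda$ by the constants $0$ and $1$, and $\kappa(j+u):=j+\lambda(u)$ for $j\in\Z$ and $u\in I$. They act on vectors coordinatewise.

We shall use the following \emph{flattening principle}: \textit{if $G$ is continuous on a box made of cubes of the unit grid, and is $\Cont^p$ on each cube, then $G\circ\kappa$ is $\Cont^p$.} Indeed, on a wall $\{x_i=j\}$, the one-sided derivatives of $G\circ\kappa$ that involve $\partial_i$ vanish, and the others depend only on the restriction to the wall.

\subsection{Generic differentiability}

\begin{lem}\label{generic}
Let $P$ be a closed box, $S\subset\R^k$ an open definable set and $p\ge0$. Let $F:P\times S\to\R^m$ be a definable map such that each $F(\cdot,z)$ is $\Cont^{2p}$. Then $F$ is $\Cont^p$ on $P\times S'$ for some dense open definable $S'\subset S$.
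\end{lem}

\begin{proof}
We take for $S'$ the set of $z$ such that $F$ is $\Cont^p$ near $P\times\{z\}$. We only have to prove that it is dense, so we may fix $a$ and assume $m=1$.

Let $p=0$. For $j\ge1$ let $\delta_j(z)$ be the largest $\delta\le1$ such that $|x-x'|<\delta$ implies $|F(x,z)-F(x',z)|\le1/j$. The positive functions $\delta_j$, and the functions $F(x,\cdot)$ for $x$ in a countable dense subset of $P$, are each continuous outside a nowhere dense set. By Baire's theorem they are all continuous at a dense set of points $z$. For such $z$ the function $F$ is continuous at every point of $P\times\{z\}$. The set of $z$ with the latter property is definable and dense, so its interior is dense.

Next we claim: \textit{if $G$ is definable and each $G(\cdot,z)$ is $\Cont^1$, then $G$ is locally Lipschitz on $P\times S$ after replacing $S$ by a dense open subset.} We may assume that $G$ and $\nabla_xG$ are continuous. Let $\Omega$ be the dense open set where $G$ is $\Cont^1$, and put $M(z):=\sup\{|\partial_{z_j}G(x,z)|:(x,z)\in\Omega\}$. Suppose that $M=\infty$ on a compact segment $J$ parallel to the $z_j$-axis. Choose a definable family of curves $\gamma_\tau:J\to P$, with graphs in $\Omega$, along which $|\partial_{z_j}G|>\tau$. Put $g_\tau(z):=G(\gamma_\tau(z),z)$. Outside a finite subset of $J$,
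$$
\tau<|g_\tau'|+\max_{P\times J}|\nabla_xG|\sum_i|\gamma_{\tau,i}'|.
$$
The functions $g_\tau$ and $\gamma_{\tau,i}$, and their numbers of intervals of monotonicity, are bounded independently of $\tau$. So the integral of the right side over $J$ is bounded as $\tau\to\infty$, a contradiction. Hence $M$ is finite and continuous on a dense open set, for each $j$. The claim follows by integrating along generic segments.

Now let $p\ge1$ and apply the claim to $\partial_x^\alpha F$ for $|\alpha|\le2p-1$. For generic $z$, the quotients $(F(\cdot,z+he_j)-F(\cdot,z))/h$ stay bounded in $\Cont^{2p-1}(P)$ as $h\downarrow0$. They converge pointwise by the monotonicity theorem. By the Arzel\`a--Ascoli theorem, their limit $F_j(\cdot,z)$ is $\Cont^{2p-2}$. By induction on $p$, the definable functions $F$, $F_j$ and $\partial_{x_i}F$ are $\Cont^{p-1}$ over a dense open subset of $S$. A continuous function of one variable with a continuous right derivative is $\Cont^1$. So $F_j=\partial_{z_j}F$, and $F$ is $\Cont^p$ there.
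\end{proof}

\section{One-parameter families and isotopies}

We first show that bounds on the slices of a map can be turned into bounds in all variables, by changing only the remaining variable. Following a derivative along a curve where it is largest is a technique of \cite{PW,BN2}. Using a single power substitution to stay polynomial in $p$ is an idea from \cite{CPW,BNZ}.

\begin{prop}\label{onevar}
Let $p\ge1$ and let $F:I^n\times I\to\R^m$ be continuous. Assume that $F(\cdot,t)$ is $2p$-bounded, uniformly in $t$. Then there is an increasing homeomorphism $\eta$ of $I$ such that $\eta$ and $F(x,\eta(u))$ are $p$-bounded.

If we only assume that $\sup_t\|F(\cdot,t)\|_{\Cont^{2p}}$ is finite for each $a$, we can still make these maps $\Cont^p$.
\end{prop}

\begin{proof}
The second assertion follows from the first on dividing $F$ by one plus the supremum. For the first, add $t$ to the components of $F$, and let $B\ge1$ be the constant of the hypothesis. By Lemma \ref{generic}, $F$ is $\Cont^p$ outside a bounded number of slices. Between them put, for $0\le k\le p$,
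$$
M_k(t):=\max\{B^{-|\alpha|}|\partial_t^k\partial_x^\alpha F_i(x,t)|:x\in I^n,\ |\alpha|\le p-k,\ 1\le i\le m\}.
$$
Then $M_0\le B$. For $k\ge1$ choose a point $\gamma(t)$ and indices $\alpha,i$ at which the maximum is attained, and put
$$
g(t):=B^{-|\alpha|}(\partial_t^{k-1}\partial_x^\alpha F_i)(\gamma(t),t).
$$
Subdivide $I$ into a bounded number of intervals on whose interiors $\alpha$ and $i$ are constant and $g$, $\gamma_j$, $M_k$ are monotone and $\Cont^p$. The chain rule gives
\begin{equation}\label{chain}
M_k\le|g'|+BM_{k-1}\sum_j|\gamma_j'|,\qquad|g|\le M_{k-1}.
\end{equation}

\step{Step 1. The first derivative.} Take $k=1$. After a further subdivision, on each interval $M_1\le(1+nB^2)|w'|$, where $w$ is one of $g,\gamma_1,\dots,\gamma_n$. Since $t$ is a component of $F$, we have $M_1\ge1$, so $w'\ne0$. The range of $w$ has length at most $2B$. Take as new parameter the affine function of $w$ that increases from $0$ to $1$. For each interval we obtain a map, again called $F$, that is continuous on $I^n\times I$, is $\Cont^p$ for $0<t<1$, and satisfies $M_1\le B_1:=2B(1+nB^2)$.

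\step{Step 2. The higher derivatives.} For this new map, subdivide again as above, simultaneously for $k=2,\dots,p$. Rescale each interval affinely to $I$. This preserves \eqref{chain} and does not increase $M_1$. Integrating \eqref{chain} over a compact interval $J\subset(0,1)$ gives
$$
|J|\min_JM_k\le(2+nB)\max_JM_{k-1}.
$$
As $M_k$ is monotone, its value at a point is its minimum on an interval to one side of that point. Starting at $t$, apply the inequality $k-1$ times with intervals of length $\br t/(2p)$, which all remain in $(0,1)$. With $B_2:=2p(2+nB)$ we get
\begin{equation}\label{Mk}
M_k(t)\le B_1(B_2/\br t)^{k-1}\qquad(1\le k\le p).
\end{equation}

\step{Step 3. Concatenation.} Substitute $t=\lambda(u)$. For $k\ge1$ and $k+|\alpha|\le p$, the derivative $\partial_u^k\partial_x^\alpha[F(x,\lambda(u))]$ is a sum of at most $k^k$ terms
$$
(\partial_t^j\partial_x^\alpha F)\,\lambda^{(k_1)}\cdots\lambda^{(k_j)},\qquad k_1+\dots+k_j=k.
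$$
By \eqref{Mk} and \eqref{lambda}, this sum is at most
$$
B_3^{k+|\alpha|+1}\,\br{\lambda(u)}\,(2\br u)^{-k}\le B_3^{k+|\alpha|+1}(2\br u)^{N-k},
$$
with $B_3$ polynomial in $B$ and $p$. It tends to $0$ uniformly at both ends of $I$. The derivatives $\partial_x^\alpha F$ with $|\alpha|\le p$ are continuous on $I^n\times I$, because $F$ is continuous and its slices are bounded in $\Cont^{p+1}$.

Let $\nu$ be the total number of pieces, which is bounded. Place them in order on the intervals $[(i-1)/\nu,i/\nu]$. The result is a $\Cont^p$ map of the form $F(x,\eta(u))$, where $F$ is now the original map. It is $p$-bounded, and $\eta$ is one of its components.
\end{proof}

The next lemma is a version of Alexander's isotopy \cite{Al} that preserves faces and has bounded derivatives. Fix an order $q\ge1$ and let $\lambda=\lambda_q$. For $\psi\in\Hh_n$ and $0<s<1$ put
$$
\Al_s[\psi](x):=\lambda(s)\,\psi\Big(\Lambda\Big(\frac xs\Big)\Big)+(1-\lambda(s))\,\Lambda\Big(\frac{x-s}{1-s}\Big),\qquad x\in I^n,
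$$
where $s$ is subtracted from each coordinate of $x$.

\begin{lem}\label{alex}
Let $\psi\in\Hh_n$ be of class $\Cont^q$.
\begin{itemize}
\item[(i)] $\Al_s[\psi]\in\Hh_n$. It maps $[0,s]^n$ onto $[0,\lambda(s)]^n$ by $x\mapsto\lambda(s)\psi(\Lambda(x/s))$.
\item[(ii)] $\Al_s[\psi]$ tends to $\Lambda$ as $s\to0$ and to $\psi\circ\Lambda$ as $s\to1$, uniformly in $x$ and $\psi$.
\item[(iii)] If $G$ is $q$-bounded on $I^n$, then so is $\lambda(s)G(\Lambda(x/s))$, uniformly in $s$. If $\psi$ is $q$-bounded, then so is $\Al_s[\psi]$, uniformly in $s$.
\item[(iv)] There is a continuous path $H_s[\psi]$, $s\in I$, of $\Cont^q$ elements of $\Hh_n$ from $\id$ to $\psi$. If $\psi$ is $q$-bounded, then so is $H_s[\psi]$, uniformly in $s$.
\end{itemize}
\end{lem}

\begin{proof}
Let $r:=\lambda(s)$ and $\psi_r(y):=r\psi(\min\{y,r\}/r)+(y-r)_+$, with the minimum and the positive part taken coordinatewise. As $\psi$ preserves the facets $\{y_i=1\}$, we have
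$$
\min\{\psi_r(y),r\}=r\psi(\min\{y,r\}/r),\qquad(\psi_r(y)-r)_+=(y-r)_+.
$$
So $\psi_r\in\Hh_n$, with inverse $(\psi^{-1})_r$. The map $\Al_s[\id]$ acts on each coordinate by an increasing homeomorphism of $I$ that sends $s$ to $r$, and $\Al_s[\psi]=\psi_r\circ\Al_s[\id]$. This proves (i), and (ii) is clear from the formula.

For $k\le q$, \eqref{lambda} gives $\lambda(s)s^{-k}\le2^k$ and $(1-\lambda(s))(1-s)^{-k}\le2^k$. This proves (iii). For (iv), run successively through the paths $(1-s)\id+s\Lambda$, $\Al_s[\psi]$ and $\psi\circ((1-s)\Lambda+s\id)$.
\end{proof}

\begin{lem}\label{extend}
Let $\psi\in\Hh_n$ be of class $\Cont^{2p}$. It extends to a homeomorphism $\widetilde\psi$ of $\R^n$ that is the identity outside $(-1,2)^n$, maps every cell of the unit grid onto itself, and is $\Cont^p$ on each cube of the grid. If $\psi$ is $2p$-bounded, then $\widetilde\psi-\id$ is $p$-bounded on each cube.
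\end{lem}

\begin{proof}
Let $H_s:=H_s[\psi]$, with $q=2p$. By Proposition \ref{onevar}, after a change of the parameter $s$ the map $H_s(x)$ is $\Cont^p$ in $(x,s)$, and it is $p$-bounded in the bounded case. Let $\pi:\R^n\to I^n$ be the nearest point map, and put
$$
w(x):=\prod_i\big(1-|x_i-\pi_i(x)|\big)_+,\qquad\widetilde\psi(x):=H_{w(x)}(\pi(x))+x-\pi(x).
$$
This map fixes each coordinate that lies outside $(0,1)$ and keeps the others in $(0,1)$. So it preserves the cells and the functions $x-\pi(x)$ and $w$. Its inverse is given by the same formula with $H_s^{-1}$. On each cube, $\pi$ is affine and $w$ is a product of affine functions.
\end{proof}

\section{Proof of the single chart theorem}

The purpose of this section is to prove Theorem \ref{main} by induction on $n$. The case $n=0$ is trivial. \textit{From now on we assume the theorem in all dimensions $<n$, for all $l$, $m$ and $p$.} We first make $f$ differentiable without any bounds, and then bound its derivatives.

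\subsection{Isolated singularities}

\begin{lem}\label{vertex}
Let $1\le c\le n$. Let $f:I^c\to\R^m$ be continuous, and of class $\Cont^{2p}$ outside the origin. Then there is $\psi\in\Hh_c$ such that $\psi$ and $f\circ\psi$ are $\Cont^p$.
\end{lem}

\begin{proof}
Put $q:=2p$ and $\lambda:=\lambda_q$, and write $f_t(x):=f(x,t)$ for $(x,t)\in I^{c-1}\times I$. Dividing $f$ by $1+\|f\|$ and applying the induction hypothesis to $f_0$, we find a $\Cont^q$ map $\psi_0\in\Hh_{c-1}$ such that $f_0\circ\psi_0$ is $\Cont^q$. After replacing $f$ by $f\circ(\psi_0\times\id)$, we may assume that $f_0$ is $\Cont^q$.

Let $g_t:=f_t-f_0$. Let $\Sigma_t$ be the set of $s\in(0,1)$ such that $\|g_t\|\le\lambda(s)$ and the derivatives of $g_t$ of order $\le q$ are bounded by $1$ on $I^{c-1}\setminus[0,\lambda(s))^{c-1}$. This set is closed upwards in $(0,1)$. By uniform continuity, each $s\in(0,1)$ belongs to $\Sigma_t$ for all small $t$. So $s(t):=t+\inf\Sigma_t$ belongs to $\Sigma_t$ for small $t>0$, and it tends to $0$ with $t$.

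Apply the induction hypothesis, with $t$ as an additional parameter, to
$$
G_t(y):=g_t\big(\lambda(s(t))\,y\big)/\lambda(s(t))\in[-1,1]^m,\qquad y\in I^{c-1}.
$$
We get $\psi_t\in\Hh_{c-1}$ such that $\psi_t$ and $G_t\circ\psi_t$ are $q$-bounded. By Lemma \ref{generic} there is $t_0>0$ such that $s(t)$ and $\psi_t(x)$ are continuous for $0<t\le t_0$. Define
$$
\varphi_0:=\Lambda,\qquad\varphi_t:=\Al_{s(t)}[\psi_t]\ \ (0<t\le t_0),\qquad\varphi_t:=\varphi_{t_0}\ \ (t\ge t_0).
$$
By Lemma \ref{alex}, this is a continuous path in $\Hh_{c-1}$ of $q$-bounded maps. Every $f_t\circ\varphi_t$ is $\Cont^q$, and we claim: \textit{$\sup_t\|f_t\circ\varphi_t\|_{\Cont^q}$ is finite.}

For $t\ge t_0$ this holds because $f$ is $\Cont^q$ on $I^{c-1}\times[t_0,1]$. For $0<t\le t_0$ it is enough to consider $g_t\circ\varphi_t$. On $[0,s(t)]^{c-1}$ this map equals
$$
\lambda(s(t))\,(G_t\circ\psi_t)(\Lambda(x/s(t))),
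$$
which is $q$-bounded by Lemma \ref{alex}(iii). Elsewhere $\varphi_t$ takes values in the region where the derivatives of $g_t$ are bounded by $1$. This proves the claim.

Now apply the second part of Proposition \ref{onevar} to $(\varphi_t(x),f_t(\varphi_t(x)))$, and put $\psi(x,u):=(\varphi_{\eta(u)}(x),\eta(u))$.
\end{proof}

\begin{lem}\label{compact}
Let $D$ be a product of $c\le n$ intervals, each equal to $[-5,5]$, $[0,5]$ or $[-5,0]$. Let $f:D\to\R^m$ be continuous, and of class $\Cont^{4p}$ outside the origin. Then there is a homeomorphism $\chi$ of $D$ that preserves the sign of each coordinate, is the identity outside $[-4,4]^c$, and is such that $\chi$ and $f\circ\chi$ are $\Cont^p$.
\end{lem}

\begin{proof}
Let $\epsilon$ range over the coordinate sign changes with $\epsilon I^c\subset D$. Apply Lemma \ref{vertex}, with order $2p$, to the tuple of all the maps $f\circ\epsilon$. Extend the resulting $\psi$ by Lemma \ref{extend}, and put $\chi_1(\epsilon y):=\epsilon\widetilde\psi(y)$ for $y\in[0,5]^c$. Then $\chi_1$ is a homeomorphism of $D$ that preserves the grid cells and is the identity outside $(-2,2)^c$. Both $\chi_1$ and $f\circ\chi_1$ are $\Cont^p$ on each grid cube.

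It remains to flatten, with compact support. Let $\bar\kappa$ be the odd function equal to $\kappa$ on $[0,2]$, to $2+v\lambda(v)$ at $2+v$ for $v\in I$, and to the identity on $[3,\infty)$. It is an increasing $\Cont^p$ homeomorphism of $\R$ that fixes the integers. Its derivatives of orders $1,\dots,p$ vanish at $0,\pm1,\pm2$. Let $\chi_2$ be the composition of the $c$ homeomorphisms that change only the coordinate $y_i$, to
$$
y_i+(\bar\kappa(y_i)-y_i)\prod_{j\ne i}\Lambda(4-|y_j|).
$$
Then $\chi_2$ is $\Cont^p$ and preserves the grid cells. It equals $\bar\kappa$ on $[-3,3]^c$ and the identity outside $[-4,4]^c$. Put $\chi:=\chi_1\circ\chi_2$. On $D\cap(-3,3)^c$, the maps $\chi$ and $f\circ\chi$ are $\Cont^p$ by the flattening principle. Outside $[-2,2]^c$ they are $\Cont^p$ because there $\chi=\chi_2$.
\end{proof}

\subsection{Smoothing without bounds}

For a single map, the next statement is contained in Paw\l{}ucki's theorem \cite{Pa}. We need it in families and with polynomial complexity. As in \cite{OS}, we modify the map in thin tubes around its singular strata.

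\begin{prop}\label{smooth}
Let $f:I^n\to\R^m$ be continuous. Then there is $\varphi\in\Hh_n$ such that $\varphi$ and $f\circ\varphi$ are $\Cont^p$.
\end{prop}

\begin{proof}
Add the coordinates of $I^n$ to the components of $f$; then we only have to make $f\circ\varphi$ of class $\Cont^p$. The map $f$ is $\Cont^{8^np}$ outside a closed set of dimension $<n$. So it is enough to apply the following assertion $n$ times: \textit{if $f$ is $\Cont^{8p}$ outside a closed set $Z$ of dimension $\le k<n$, then for some $\varphi\in\Hh_n$ the map $f\circ\varphi$ is $\Cont^p$ outside a closed set of dimension $<k$.} Here dimension $<0$ means empty.

\step{Step 1. Normal slices.} Decompose $Z$ into $\Cont^p$ cells, each contained in an open face of $I^n$, and let $C$ be a cell of dimension $k$. After permuting coordinates, $C$ is the graph of a $\Cont^p$ map $\xi:U\to I^c$, where $U\subset(0,1)^k$ is open and $c=n-k$. Each $\xi_j$ is identically $0$, is identically $1$, or takes values in $(0,1)$. Accordingly let $D_j$ be $[0,5]$, $[-5,0]$ or $[-5,5]$, and put $D:=\prod_jD_j$.

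Remove from $U$ the points $z$ with $(z,\xi(z))\in\cl(Z\setminus C)$. They form a closed subset of $U$ of dimension $<k$. Let $W$ be the open set of $(z,r)\in U\times(0,1)$ such that $10nr$ is smaller than the distance from $(z,\xi(z))$ to $Z\setminus C$ and to the facets of $I^n$ that do not contain $C$. For $(z,r)\in W$, the map $y\mapsto f(z,\xi(z)+ry)$ is defined on $D$ and is $\Cont^{8p}$ outside the origin.

Lemma \ref{compact}, with order $2p$ and parameters $(z,r)$, gives homeomorphisms $\chi_{z,r}$ of $D$. By Lemma \ref{generic}, the maps
$$
\chi_{z,r}(y)\qquad\text{and}\qquad f(z,\xi(z)+r\chi_{z,r}(y))
$$
are $\Cont^p$ in $(y,z,r)$ on $D\times W'$, for a dense open set $W'\subset W$.

\step{Step 2. The radius.} Take a $\Cont^p$ cell decomposition of $\R^{k+1}$ compatible with $W'$ and $U\times\{0\}$. Let $U'\subset U$ be an open cell of the base. The first band above $U'\times\{0\}$ meets $W$, so it lies in $W'$. Thus there is a continuous function $r_1>0$ on $U'$ such that $(z,r)\in W'$ for $0<r<r_1(z)$. We need: \textit{a $\Cont^p$ function $r$ on $U'$ with $0<r<r_1$ that tends to $0$ at the boundary of $U'$.}

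Let $v:U'\to(0,1)^k$ be the $\Cont^p$ diffeomorphism that straightens the cell one coordinate at a time. The function $w:=\prod_iv_i(1-v_i)$ is positive and the sets $\{w\ge s\}$, $s>0$, are compact. So
$$
\mu(s):=\min\big(\{s\}\cup\{r_1(z):w(z)\ge s\}\big)
$$
is positive. Choose $s_0\in(0,1)$ such that $\mu$ is $\Cont^p$ on $(0,2s_0)$. Then $r(z):=\frac12\mu(s_0w(z))$ has the required properties.

\step{Step 3. The tubes.} For each pair $(C,U')$, let $C'$ be the graph of $\xi$ over $U'$ and let
$$
T:=\{(z,\xi(z)+r(z)y):z\in U',\ y\in D\cap(-5,5)^c\}.
$$
This is an open neighbourhood of $C'$ in $I^n$. These tubes are pairwise disjoint: for the same $C$ they lie over disjoint cells, and for different $C$ this follows from the definition of $W$. Define $\varphi$ on each tube by
$$
\varphi(z,\xi(z)+r(z)y):=(z,\xi(z)+r(z)\chi_{z,r(z)}(y)),
$$
and let $\varphi$ be the identity elsewhere. It is a bijection. It preserves faces, because $T$ meets only the facets that contain $C$, and these are given by equations $y_j=0$.

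Since $r$ tends to $0$ at the boundary of $U'$, the closure of the set of points of $T$ moved by $\varphi$ lies in $T\cup(\cl(C')\setminus C')$. For the same reason, the displacement tends to $0$ at the points of $\cl(C')\setminus C'$. Hence $\varphi$ is continuous, so $\varphi\in\Hh_n$.

Let $Z'$ be the closure of the union of $Z\setminus\bigcup C'$ and all the sets $\cl(C')\setminus C'$. It has dimension $<k$. On each tube, $f\circ\varphi$ is $\Cont^p$ by Steps 1 and 2. A point outside $Z'$ and outside the tubes is not in $Z$, and $\varphi$ is the identity near it. So $f\circ\varphi$ is $\Cont^p$ outside $Z'$.
\end{proof}

\subsection{Bounding the derivatives}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to make $\varphi$ and $f\circ\varphi$ $p$-bounded, since $B^{|\alpha|+1}\le(B^2)^{|\alpha|}$ for $|\alpha|\ge1$. Put $q:=2p$. Let $\varphi^0$ be given by Proposition \ref{smooth} with order $q$. If $\varphi$ works for $(\varphi^0,f\circ\varphi^0)$, then $\varphi^0\circ\varphi$ works for $f$. So we may assume that $f$ is $\Cont^q$, although we have no bound on its derivatives.

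\step{Step 1. Charts on the slices.} Write $f_t(x):=f(x,t)$ for $(x,t)\in I^{n-1}\times I$. By induction there is a definable family $\varphi_t\in\Hh_{n-1}$ such that $\varphi_t$ and $f_t\circ\varphi_t$ are $q$-bounded. By Lemma \ref{generic}, $\varphi_t(x)$ is continuous outside a bounded number of levels $0=t_0<\dots<t_\nu=1$. Choose $\delta>0$ so small that the intervals $J_i:=I\cap[t_i-\delta,t_i+\delta]$ are disjoint and
\begin{equation}\label{window}
\|f_t-f_{t'}\|_{\Cont^q}\le1\qquad(t,t'\in J_i).
\end{equation}
The size of $\delta$ will not enter any bound.

\step{Step 2. Removing the jumps.} On $J_0$ and $J_\nu$ replace $\varphi_t$ by $\varphi_\delta$ and $\varphi_{1-\delta}$ respectively. For $0<i<\nu$ put $\varphi_\pm:=\varphi_{t_i\pm\delta}$. Apply the induction hypothesis to the continuous map
$$
\varphi_+^{-1}\circ\varphi_-:I^{n-1}\to I^{n-1}.
$$
We obtain $\psi_-\in\Hh_{n-1}$ such that $\psi_-$ and $\psi_+:=\varphi_+^{-1}\circ\varphi_-\circ\psi_-$ are both $q$-bounded. They satisfy
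$$
\varphi_-\circ\psi_-=\varphi_+\circ\psi_+.
$$
On the left half of $J_i$, replace $\varphi_t$ by $\varphi_-\circ H_s[\psi_-]$, with $s$ increasing affinely from $0$ to $1$. On the right half, replace it by $\varphi_+\circ H_s[\psi_+]$, with $s$ decreasing from $1$ to $0$. The new family is continuous on the whole of $I$.

For $t\in J_i$, the new chart has the form $\varphi_{t'}\circ H$. Here $t'$ is an endpoint of $J_i$, $\varphi_{t'}$ is the old chart, and $H$ is $q$-bounded by Lemma \ref{alex}(iv). So the new chart is $q$-bounded. By \eqref{window}, so is
$$
f_t\circ\varphi_{t'}\circ H=(f_{t'}\circ\varphi_{t'})\circ H+(f_t-f_{t'})\circ\varphi_{t'}\circ H.
$$

\step{Step 3. Conclusion.} With the new family, $F(x,t):=(\varphi_t(x),f_t(\varphi_t(x)))$ satisfies the hypothesis of Proposition \ref{onevar}. Let $\eta$ be the resulting homeomorphism, and put $\varphi(x,u):=(\varphi_{\eta(u)}(x),\eta(u))$. Then $\varphi\in\Hh_n$, and both $\varphi$ and $f\circ\varphi$ are $p$-bounded.
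\end{proof}

\section{Triangulations with bounded derivatives}

We now insert Theorem \ref{main} into the classical construction of triangulations by projection \cite[Ch.~8]{vD}.

\begin{proof}[Proof of Theorem \ref{triang}]
We argue by induction on $n$, the case $n=0$ being trivial. It is enough to make $h$ and $f\circ h$ $p$-bounded on each simplex, with some constant $B\ge2$. Indeed, (iii) then holds after $O_n(\log B)$ barycentric subdivisions, and these multiply the number of simplices by $\poly_n(B)$.

\step{Step 1. Reduction to sets.} Extend $f$ to $I^n$ and add $X$ to the sets $E_i$. Since $X$ is closed, it will correspond to a subcomplex, so we may assume $X=I^n$. Let $\varphi$ be given by Theorem \ref{main}. An injective definable $\Cont^p$ map on a cell is an immersion outside a subset of smaller dimension. Hence $I^n$ has a finite partition into $\Cont^p$ cells, compatible with the sets $\varphi^{-1}(E_i)$, on each of which $\varphi$ is an immersion. If $h$ is a $p$-bounded triangulation that satisfies (ii) and is compatible with these cells, then $\varphi\circ h$ is as required. So we may disregard $f$.

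\step{Step 2. Covering the boundaries by graphs.} Add $I^n$ to the sets $E_i$, and let $Z$ be the union of their boundaries in $\R^n$. It is compact of dimension $<n$. By the good directions lemma \cite[Ch.~7, \S4]{vD}, there is a direction such that every line in that direction meets $Z$ in a finite set. Apply a similarity of ratio $1/(2n)$ that makes this direction vertical and moves all the sets into $(0,1)^n$. It is enough to triangulate $I^n$ compatibly with the new sets, pass to a subcomplex, and undo the similarity.

Now $Z$ is a union of a bounded number of graphs of continuous functions on cells of $I^{n-1}$. By induction, triangulate $I^{n-1}$ compatibly with these cells. Each function extends continuously from the image of an open simplex to its closure. Indeed, its limit values at a boundary point form a connected subset of a finite fibre of $Z$. Extend all these functions continuously to $I^{n-1}$, with values in $I$, add the constants $0$ and $1$, and rearrange pointwise. We get continuous functions $0=\xi_0\le\dots\le\xi_k=1$ whose graphs cover $Z$.

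\step{Step 3. Lifting a triangulation.} Apply the induction hypothesis to the functions $\xi_j$ and $(\xi_j-\xi_{j-1})^{1/(p+2)}$, and to the sets $\{\xi_{j-1}=\xi_j\}$ and $\{x:(x,\xi_j(x))\in E_i\}$. Let $g:|L|\to I^{n-1}$ be the resulting triangulation, and put
$$
\rho_j:=(\xi_j-\xi_{j-1})^{1/(p+2)}\circ g.
$$
After one barycentric subdivision, the zero set of $\rho_j$ meets each simplex in a face, possibly empty. Let $\ell_j$ be affine on the simplices, equal to $0$ at the vertices where $\rho_j=0$ and to $1$ at the others. Then $\ell_j$ and $\rho_j$ have the same zeros. Since $\rho_j$ has bounded gradient, $\rho_j\le B\ell_j$ with $B\geq1$ bounded.

Put $y_j:=\ell_1+\dots+\ell_j$ and $y_0:=0$. The polyhedron $\{(u,y):u\in|L|,\ 0\le y\le y_k(u)\}$ is the union of the cells
$$
\{(u,y):u\in\sigma,\ y_{j-1}(u)\le y\le y_j(u)\},\qquad\sigma\in L.
$$
Order the vertices of $L$ and raise the graph of $y_{j-1}$ to that of $y_j$ one vertex at a time. This triangulates all the cells compatibly, by a complex $K$ of bounded size. On such a cell define
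$$
h(u,y):=\Big(g(u),\ \xi_{j-1}(g(u))+(y-y_{j-1}(u))\,\frac{\rho_j(u)^{p+2}}{\ell_j(u)}\Big),
$$
where the quotient is $0$ if $\ell_j(u)=0$. Then $h$ is a homeomorphism onto $I^n$.

Over an open simplex of $L$, it maps the graph of $y_j$ onto the graph of $\xi_j$, and each open band onto the corresponding band, by $\Cont^p$ embeddings. This gives (ii). Each such graph lies inside or outside each $E_i$ by the choice of $g$. The same holds for each band, as it is connected and misses $Z$. This gives (i).

It remains to show: \textit{$\rho^{p+2}/\ell$ is $p$-bounded on each simplex, where $\rho=\rho_j$ and $\ell=\ell_j$.} Where $\ell>0$, a derivative of order $r\le p$ is a sum of terms $\rho^{p+2-b}\ell^{-1-c}$ with $b+c\le r$, each multiplied by derivatives of $\rho$ and $\ell$ of total order $r$. The absolute values of the numerical coefficients add up to at most $(3p+3)^r$. Since $0\le\rho\le1$,
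$$
\rho^{p+2-b}\ell^{-1-c}\le\rho\,(\rho/\ell)^{1+c}\le B^{1+r}\rho.
$$
So these derivatives satisfy the required bounds and extend continuously by $0$ to $\{\ell=0\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mesh}]
Take $h$ from Theorem \ref{triang}. On each simplex, let $P$ be the Lagrange interpolant of $h$ of degree $p$ at the points with barycentric coordinates in $\frac1p\Z$. These interpolants agree on common faces. In barycentric coordinates $u_v$, the Lagrange basis consists of the products $\prod_v\binom{pu_v}{\beta_v}$ with $|\beta|=p$. The sum of their absolute values is at most $\sum_\beta p^p/\beta!\le(e(n+1))^p$. By (iii), each component of $h$ is within $1/p!$ of its Taylor polynomial of degree $p-1$. Hence $\|h-P\|\le2\sqrt n\,(e(n+1))^p/p!$, and some $p=O_n(\log(1/\veps))$ suffices.
\end{proof}

\section{Approximation that preserves the image}

Since Theorem \ref{main} is uniform, we can apply it on all the cubes of a grid with the same constant.

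\begin{prop}\label{grid}
Let $f$ range over a definable family of continuous maps $I^n\to\R^m$, and let $p\ge1$. There is a constant $B$ with the following property. For each $f$ and each integer $M\ge1$ there is a definable $\varphi\in\Hh_n$ that preserves every cube $Q$ of the grid of mesh $1/M$, such that $\varphi$ and $f\circ\varphi$ are $\Cont^p$ and
$$
|\partial^\alpha(f\circ\varphi)|\le(BM)^{|\alpha|}\diam f(Q)\quad\text{on }Q\qquad(1\le|\alpha|\le p).
$$
For a semialgebraic family of complexity $d$ with $l$ parameters, $B\le\poly_{n,l}(d,p)$.
\end{prop}

\begin{proof}
Rescale so that the grid is the unit grid on $[0,M]^n$, and identify each cube $Q=v+I^n$ with $I^n$. Put $f_Q:=(f|_Q-f(v))/\diam f(Q)$, or $f_Q:=0$ if $f$ is constant on $Q$. The maps $f_Q$ take values in $[-1,1]^m$. They all belong to one definable family, with parameters $(a,1/M,v/M)$.

Colour the cubes by $v$ modulo $3$. We construct one homeomorphism $\varphi_j$ for each of the $3^n$ colours. It will preserve the grid cells, and its restrictions to the cubes will belong to a $p$-bounded definable family that does not depend on $M$.

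Suppose that $\Phi:=\varphi_1\circ\dots\circ\varphi_{j-1}$ has been constructed. The maps $f_Q\circ\Phi|_Q$ again belong to one definable family. For the cubes $Q$ of colour $j$, Theorem \ref{main} gives $\psi_Q$ such that $\psi_Q$ and $f_Q\circ\Phi\circ\psi_Q$ are $2p$-bounded. The extensions $\widetilde\psi_Q$ of Lemma \ref{extend} move disjoint sets of points. Let $\varphi_j$ be their composition. On a given cube, $\varphi_j$ depends definably on the same parameters and on $v$ modulo $3$, so the induction continues.

The later homeomorphisms preserve $Q$ and are $p$-bounded on it. Hence $f_Q\circ\varphi_1\circ\dots\circ\varphi_{3^n}$ is $p$-bounded on every cube $Q$. Put $\varphi:=\varphi_1\circ\dots\circ\varphi_{3^n}\circ\kappa$. By the flattening principle, $\varphi$ and $f\circ\varphi$ are $\Cont^p$. Undoing the rescaling gives the estimate.
\end{proof}

To pass from the cube to a general domain we use the squeezing maps introduced in \cite{Ca1}.

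\begin{proof}[Proof of Theorem \ref{approx}]
For $X=I^n$, apply Proposition \ref{grid} with $M=\lceil\sqrt n/\delta\rceil$, and extend $f\circ\varphi$ beyond the cube by the usual reflection formulas of order $p$.

In general, let $b:X\to|K|$ be a definable homeomorphism onto a compact polyhedron. Extend $b$ continuously and compose with a PL retraction onto $|K|$. This gives a continuous definable extension $R:U\to|K|$ of $b$ to a compact neighbourhood $U$ of $X$. If $b$ is bi-Lipschitz, we use McShane's extension, and then $R$ is Lipschitz.

\step{Step 1. Squeezing.} Let $0<\veps\le1/2$. On a maximal simplex $\sigma$ of positive dimension, with barycentre $o$, put
$$
s_\veps(y):=o+\frac{y-o}{\max\{1-\veps,\mu(y)\}},
$$
where $\mu$ is the Minkowski gauge of $\sigma$ centred at $o$. Let $s_\veps$ fix the isolated vertices. Then $s_\veps:|K|\to|K|$ is continuous and moves points by at most $2\veps\diam|K|$. It maps $\sigma_\veps:=o+(1-\veps)(\sigma-o)$ onto $\sigma$.

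Barycentric coordinates are Lipschitz on $|K|$, and those of $\sigma$ are at least $\veps/(\dim\sigma+1)$ on $\sigma_\veps$. So there is $c_0>0$, depending only on $K$, such that the closed ball of radius $2c_0\veps$ in $|K|$ about any $y\in\sigma_\veps$ lies in the relative interior of $\sigma$. We take $c_0$ so small that this also holds for isolated vertices.

We claim: \textit{if $u:|K|\to|K|$ is continuous and moves points by at most $c_0\veps$, then $s_\veps\circ u$ is surjective.} Let $y\in\sigma_\veps$. The map $x\mapsto y+x-u(x)$ sends the closed ball of radius $c_0\veps$ about $y$ in $\sigma$ to itself. By Brouwer's theorem it has a fixed point $x$, and then $u(x)=y$. The claim follows.

\step{Step 2. The function $\theta$.} Given $\delta$, choose $\veps$ definably so that
$$
|y-y'|\le(c_0+2\diam|K|)\veps\ \Longrightarrow\ |b^{-1}(y)-b^{-1}(y')|\le\delta/2.
$$
Next choose $\theta=\theta(\delta)\in(0,1]$ definably so that $x\in X$ and $|x'-x|\le\theta$ imply $x'\in U$ and $|R(x')-R(x)|\le c_0\veps$. In the bi-Lipschitz case, $\veps$ and $\theta$ can be taken proportional to $\delta$. The map $T_\delta:=b^{-1}\circ s_\veps\circ R:U\to X$ has two properties:
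\begin{itemize}
\item[(a)] $|T_\delta(x')-x|\le\delta/2$ whenever $x\in X$ and $|x'-x|\le\theta$;
\item[(b)] $T_\delta(\varphi(X))=X$ for every continuous $\varphi:X\to\R^n$ that moves points by at most $\theta$.
\end{itemize}
Property (a) follows from the choices just made, and (b) is the claim of Step 1 for $u=R\circ\varphi\circ b^{-1}$.

\step{Step 3. Conclusion.} Extend $f\circ T_\delta$ to a continuous map $F_\delta$ on a fixed cube of side at least $1$ that contains $U$. These maps form a definable family, with $\delta$ as an additional parameter. Apply Proposition \ref{grid} to it, with a grid whose cubes have diameter between $\theta/2$ and $\theta$, and put $g:=F_\delta\circ\varphi$.

The homeomorphism $\varphi$ moves points by at most $\theta$. So (b) gives $g(X)=f(X)$, and (a) gives $\|f-g\|\le\omega_f(\delta)$. If a grid cube $Q$ meets $X$, then (a) shows that $T_\delta(Q)$ has diameter at most $\delta$, so $\diam F_\delta(Q)\le\omega_f(\delta)$. The estimate of Proposition \ref{grid} is then the required bound on $\partial^\alpha g$. Its constant does not depend on $\delta$, nor on the member $f$ of a definable family.
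\end{proof}

\end{document}
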